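\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notations}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title[Gaps and singularities for typical twist maps]{Gaps and singularities of discrete weak K.A.M. solutions for typical exact twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any exact twist map and almost every potential, be it finitely differentiable, smooth or analytic, we describe the Aubry-Mather sets of all irrational rotation numbers simultaneously. Each is either a circle with minimal dynamics or a Cantor set with at most three orbits of gaps. The singularities of the corresponding discrete weak K.A.M. solution form at most three trees under the singular dynamics of Du and Su. In particular, no invariant circle of a typical twist map carries a Denjoy counterexample.

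For typical potentials of finite smoothness, we also prove that all irrational invariant circles have Diophantine rotation numbers and are bi-H\"older conjugate to rotations, with uniform constants and with no assumption of near integrability. As an application, we solve a problem posed by Mather in 1988: the Diophantine exponent beyond which invariant circles of arbitrary twist maps can be destroyed in the $C^r$ topology grows linearly in $r$.
\end{abstract}

\maketitle

\section{Introduction}
Since Poincar\'e and Birkhoff, twist maps of the annulus have been the simplest model for the coexistence of regular and chaotic motion. By the theory of Aubry and Mather (see \cite{Ban88}), every irrational number is the rotation number of a minimizing invariant set, which is either a circle or a Cantor set. For a general map these sets can be complicated:
\begin{itemize}
\item the Cantor set may have several orbits of gaps, called \emph{holes} \cite{BM94};
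\item it may lie on an invariant circle, which then carries a Denjoy counterexample, as in Herman's examples of class $C^{3-\varepsilon}$ \cite{Her83};
\item an invariant circle may have a Liouville rotation number and a very irregular conjugacy.
\end{itemize}
The search for irregular circles, prompted by a problem of Mather \cite[Problem 3.1.1]{MY02}, has led from \cite{Arn11,AF22} to the $C^\infty$ examples of Wang \cite{Wan26}, who lists the analytic case as open.

One expects typical maps to behave better. Mather \cite{Mat88} destroys the circle of a prescribed Liouville rotation number by a $C^\infty$-small perturbation. Le Calvez \cite{LC88} shows that a generic map has hyperbolic Aubry-Mather sets for an open and dense set of rotation numbers, and such sets have dimension zero \cite{Mac87}. These results leave out the rotation numbers at which circles break up, which depend on the map. Our aim is to describe \emph{all} irrational rotation numbers of a typical map at once.

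Let $f$ be an exact twist map with generating function $S$. For a potential $V\in C^2(\T)$, let $f_V$ be the twist map generated by $S_V(x,y)=S(x,y)+V(x)$. We choose the potential at random:
\begin{equation}\label{eq:V}
V(x)=\sum_{n\ge1}a_n\big(\xi_n\cos2\pi nx+\xi_n'\sin2\pi nx\big),
\end{equation}
where $\xi_n,\xi'_n$ are independent standard Gaussian variables and the $a_n$ are \emph{any} positive weights with $\sum n^2a_n<\infty$. For instance, $a_n=n^{-r-2}$ gives potentials of class $C^r$, and $a_n=e^{-n^2}$ gives entire ones. Since $S$ is arbitrary and the weights can be scaled, a property of almost every $V$ is prevalent in the sense of \cite{HSY92}, and in particular dense, in the corresponding class.

For a cohomology class $c\in\R$, let $u_c$ be a discrete weak K.A.M. solution of $f_V$ and let $\alpha$ be Mather's function. When the rotation number $\alpha'(c)$ is irrational, we write $\A_c\subset\R$ for the projected Aubry set and $\M_c\subset\A_c$ for its recurrent part, the projected Mather set. Orbits are always counted modulo integer translations. Our first result is the following.

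\begin{theorem}\label{thm:holes}
Let $f$ be a twist map. For almost every $V$, and for every $c$ such that $\alpha'(c)$ is irrational, one of the following holds:
\begin{enumerate}
\item $\M_c=\R$, so that $f_V$ has an invariant circle on which it is topologically conjugate to the rotation by $\alpha'(c)$;
\item $\M_c/\Z$ is a Cantor set, and the number of its holes plus the number of orbits in $\A_c\setminus\M_c$ is at most three.
\end{enumerate}
Call $\alpha'(c)$ \emph{exceptional} if $\M_c\ne\R$ and either this sum exceeds one or $\M_c$ has positive Lebesgue measure. For almost every $V$, the exceptional numbers form a set of Hausdorff dimension at most $1/2$. A prescribed irrational number is almost surely not exceptional.
\end{theorem}

An invariant circle with a wandering interval would contain uncountably many non-recurrent orbits of the Aubry set. So Denjoy's theorem holds on all the invariant circles of a typical map, although these circles are only known to be Lipschitz.

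\begin{corollary}\label{cor:denjoy}
Let $f$ be a twist map. For almost every $V$, no invariant circle of $f_V$ carries a Denjoy counterexample. This applies in particular to real-analytic maps and entire potentials.
\end{corollary}

To follow the evolution of the gaps, Du and Su \cite{DS24} introduced the singular dynamics
\[
\Sigma_+(x)=\mathop{\arg\max}_{y\in\R}\{u_c(y)-S_V(x,y)-c(x-y)\}.
\]
They proved that $\Sigma_+$ is the lift of a monotone circle map with rotation number $\alpha'(c)$, and that it propagates the set $\Sing(u_c)$ of non-differentiability points of $u_c$. They deduced that $\Sing(u_c)/\Z$ is empty or infinite when $\alpha'(c)$ is irrational. Say that two singular points $x,y$ lie in the same \emph{tree} if $\Sigma_+^k(x)-\Sigma_+^l(y)\in\Z$ for some $k,l\ge0$.

\begin{theorem}\label{thm:trees}
Let $f$ be a twist map. For almost every $V$, and for every $c$ such that $\alpha'(c)$ is irrational:
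\begin{enumerate}
\item[(a)] $\Sing(u_c)=\emptyset$ if and only if $\M_c=\R$;
\item[(b)] otherwise $\Sing(u_c)$ consists of at most three trees, and of exactly one unless $\alpha'(c)$ is exceptional;
\item[(c)] every point outside $\A_c$ falls into one of these trees after finitely many iterations of $\Sigma_+$.
\end{enumerate}
\end{theorem}

We next turn to the solutions without singularities. If the weights decay only polynomially, we obtain a converse to the K.A.M. theorem in the H\"older category, valid for all irrational circles.

\begin{theorem}\label{thm:circles}
Let $f$ be a twist map. Assume that $\inf_n n^\sigma a_n>0$ for some $\sigma>3$, and put $N=\lceil\sigma/2\rceil+6$. There is $\kappa=\kappa(\sigma)>0$ with the following property. For almost every $V$ and every $R>0$ there is $C$ such that each invariant circle of $f_V$ with irrational rotation number $\omega\in[-R,R]$ satisfies:
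\begin{enumerate}
\item[(i)] $|q\omega-p|\ge C^{-1}q^{-N}$ for all integers $p$ and $q\ge1$;
\item[(ii)] the induced circle map is conjugate to the rotation by a homeomorphism which, together with its inverse, is $\kappa$-H\"older with constant $C$.
\end{enumerate}
\end{theorem}

The \emph{Diophantine exponent} of $\omega$ is the infimum of the $N$ for which (i) holds with some $C$. Mather \cite[p.~212]{Mat88} considered the infimum $\gamma(r)$ of the numbers $\gamma$ with the following property: whenever $\omega$ has exponent at least $\gamma$, every $C^\infty$ twist map is a $C^r$ limit of $C^\infty$ twist maps with no invariant circle of rotation number $\omega$. His construction gives $\gamma(r)=O(r^2)$, and K.A.M. theory gives a linear lower bound. He asked for the true order of growth. The nearly integrable case is treated in \cite{Wan23}, where the general case is recorded as open.

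\begin{corollary}\label{cor:mather}
Let $f$ be a twist map, $r\ge1$ an integer, and $\omega$ an irrational number with Diophantine exponent greater than $r/2+8$. There are trigonometric polynomials $V$, arbitrarily small in $C^{r+1}$, such that $f_V$ has no invariant circle with rotation number $\omega$. Hence $\gamma(r)\le r/2+8$, and the growth in Mather's problem is linear.
\end{corollary}

The finitely differentiable K.A.M. theorem \cite{Sal04} shows that the slope $1/2$ cannot be improved, here or in Theorem~\ref{thm:circles}(i).

The proofs rest on one observation. Closing up a minimizing orbit after $q$ steps gives a periodic configuration whose action exceeds the minimum by $O(q^{-2})$. The two edges of a gap give two such configurations, and several holes give several independent near-ties. For a random potential, $j$ independent near-ties have probability $O(q^{-j})$, while there are only $O(q)$ relevant fractions with denominator $q$. Thus $j=3$ does not occur.

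The use of concavity with respect to the potential goes back to Ma\~n\'e \cite{Man96}. Bernard and Contreras \cite{BC08} combined it with a dimension count to bound the number of ergodic minimizing measures in all cohomology classes. Their theorem does not detect holes, since an irrational Aubry-Mather set carries only one invariant measure. Our probability estimate is a relative of the isolation lemma of \cite{MVV87}, and we prove it by Aleksandrov's argument on gradient images (see \cite{Gut01}).

\begin{remark}
We do not claim that the number three is optimal; we expect that a typical map has no exceptional rotation number. We also do not prove that the circles of a typical map are $C^1$. Finally, our results concern almost every potential and say nothing about a given one, such as that of the standard map.
\end{remark}

\subsection{Notations and Hypotheses}
\begin{notation}\leavevmode
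\begin{itemize}
\item $\T=\R/\Z$. Functions on $\T$ are identified with periodic functions on $\R$. Invariant circles are homotopically nontrivial.
\item A \emph{$(p,q)$-configuration} is a sequence $y\in\R^\Z$ with $y_{i+q}=y_i+p$. Its \emph{action} is $\sum_{i=0}^{q-1}S_V(y_i,y_{i+1})$. It is an \emph{$\eta$-minimizer} if its action exceeds the least action of a $(p,q)$-configuration by at most $\eta$.
\item For a periodic function $\psi$, possibly vector valued, $\psi[y]=\sum_{i=0}^{q-1}\psi(y_i)$.
\item If $\psi=\alpha_0+\sum_{n\geq1}(\alpha_n\cos2\pi nx+\beta_n\sin2\pi nx)$, then $\|\psi\|_H^2=\sum_{n\ge1}(\alpha_n^2+\beta_n^2)/a_n^2$.
\item For irrational $\omega$, the fractions $p_n/q_n$ are its convergents and $\delta_n=q_n\omega-p_n$ (see Appendix~\ref{app}).
\end{itemize}
\end{notation}

Throughout the paper we assume the following.

\begin{hypothesis}\label{hyp:S}
The function $S:\R^2\to\R$ is $C^2$, with $S(x+1,y+1)=S(x,y)$ and $\partial_1\partial_2S<0$. The maps $y\mapsto\partial_1S(x,y)$ and $x\mapsto\partial_2S(x,y)$ are onto $\R$.
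\end{hypothesis}

\begin{hypothesis}\label{hyp:a}
The weights in \eqref{eq:V} are positive and $\sum n^2a_n<\infty$.
\end{hypothesis}

By Hypothesis~\ref{hyp:a}, $V$ is almost surely $C^2$, and then $S_V$ satisfies Hypothesis~\ref{hyp:S}. In particular $S_V$ is superlinear in $|y-x|$, and the three hypotheses of \cite{DS24} hold at every cohomology class.

\subsection{Plan for this paper}
Section~\ref{sec:wkam} recalls discrete weak K.A.M. theory, relates trees to gaps, and proves the closing and probability estimates. Theorems~\ref{thm:holes} and \ref{thm:trees} are proved in Section~\ref{sec:holes}. Theorem~\ref{thm:circles} and Corollary~\ref{cor:mather} are proved in Section~\ref{sec:circles}. Appendix~\ref{app} lists the facts on continued fractions that we use.

\section{Discrete weak K.A.M. theory and periodic configurations}\label{sec:wkam}

\subsection{The Aubry set and the singular dynamics}
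Fix $V$ and $c$, and assume that $\omega=\alpha'(c)$ is irrational. Every irrational number arises in this way, and $u_c$ is then unique up to a constant (see \cite{Ban88,Mat90,DS24}). The weak K.A.M. equation says that the function
\[
L(x,y)=S_V(x,y)+c(x-y)+\alpha(c)+u_c(x)-u_c(y)
\]
satisfies $\min_xL(x,y)=0$ for every $y$. A pair $(x,y)$ is \emph{calibrated} if $L(x,y)=0$. Thus every point has a calibrated predecessor. The set $\A_c$ consists of the points $x_0$ that begin an infinite chain of calibrated pairs $(x_0,x_1),(x_1,x_2),\dots$. It is closed, nonempty and periodic. We use the following results.

\begin{proposition}[{\cite[Sections 2 and 3]{DS24}}]\label{prop:DS}\leavevmode
\begin{enumerate}
\item[(i)] $\Sigma_+$ is continuous and non-decreasing, commutes with integer translations, and has rotation number $\omega$. It maps $\Sing(u_c)$ into itself.
\item[(ii)] If $(x,y)$ is calibrated, then $y=\Sigma_+(x)$ and $x\notin\Sing(u_c)$.
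\item[(iii)] If $y\notin\Sing(u_c)$, then $\Sigma_+^{-1}(y)$ is a single point, the calibrated predecessor of $y$.
\end{enumerate}
\end{proposition}

It follows that $\A_c$ contains no singular point, that $\Sigma_+^{-1}(\A_c)=\A_c$, and that $\Sigma_+$ is an increasing bijection of $\A_c$. Let $g$ be the homeomorphism of $\R$ that equals $\Sigma_+$ on $\A_c$ and is affine on each complementary interval. By Poincar\'e's theory there is a continuous non-decreasing map $\theta:\R\to\R$ with
\[
\theta(x+1)=\theta(x)+1,\qquad\theta\circ g=\theta+\omega .
\]
The set $\M_c$ is the lift of the unique minimal set of $g$. Its gaps are the interiors of the non-degenerate fibres of $\theta$. If $f_V$ has an invariant circle with rotation number $\omega$, then by Birkhoff's theorem it is a Lipschitz graph, and it is classical that its orbits are calibrated. In that case $\A_c=\R$ and $g$ is the induced circle map.

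The next proposition holds for every twist map.

\begin{proposition}\label{prop:trees}
Every point outside $\A_c$ is mapped into $\Sing(u_c)$ by some iterate of $\Sigma_+$. The trees are in bijection with the orbits of the components of $\R\setminus\A_c$.
\end{proposition}

\begin{proof}
Suppose that the forward orbit of $x$ avoids $\Sing(u_c)$. By Proposition~\ref{prop:DS}(iii), all its consecutive pairs are calibrated, so $x\in\A_c$. This proves the first claim.

The map $\Sigma_+$ sends each component of $\R\setminus\A_c$ onto a component. Hence each tree lies in one orbit of components, and each such orbit contains a tree. It remains to show that two points $a<b$ of the same component eventually have the same image.

Suppose instead that $\Sigma_+^k(a)<\Sigma_+^k(b)$ for all $k$. Choose a point strictly between these two images and take $k$ successive calibrated predecessors. By monotonicity we arrive at a point $z_k\in(a,b)$ such that $L(\Sigma_+^iz_k,\Sigma_+^{i+1}z_k)=0$ for $0\le i<k$. A limit point of $(z_k)$ belongs to $\A_c\cap[a,b]$, which is empty. This is a contradiction.
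\end{proof}

\subsection{Closing up calibrated orbits}
\begin{lemma}\label{lem:closing}
For every $V\in C^2(\T)$ and $R>0$ there is $K_0$ with the following property. Assume $|\omega|\le R$. Let $x\in\A_c$, write $x_i=g^i(x)$, and suppose that
\[
|x_{k+q}-x_k-p|\le s\le1 .
\]
Then the $(p,q)$-configuration $y$ with $y_i=x_i$ for $k\le i<k+q$ is a $K_0s^2$-minimizer.
\end{lemma}

\begin{proof}
For $(p,q)$-configurations, the sum of $L$ over one period differs from the action by the constant $q\alpha(c)-cp$. Since $L\ge0$, the action of $y$ exceeds the minimum by at most the sum of $L$ along $y$. Only one term of that sum can be nonzero, namely $L(x_{k+q-1},x_k+p)$. It is at most $\Phi(x_k+p)$, where
\[
\Phi(w)=L(x_{k+q-1},w)+L(w,x_{k+q+1}).
\]
The terms $u_c(w)$ and $cw$ cancel, so $\Phi(w)$ equals $S_V(x_{k+q-1},w)+S_V(w,x_{k+q+1})$ plus a constant. Thus $\Phi$ is $C^2$, non-negative, and vanishes at $x_{k+q}$. As $|x_{i+1}-x_i|\le R+1$, its second derivative within distance $1$ of $x_{k+q}$ is bounded in terms of $S_V$ and $R$. Taylor's formula concludes the proof.
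\end{proof}

\subsection{Independent near-ties are unlikely}
\begin{definition}
Let $\Psi=(\psi_1,\dots,\psi_j)$ be smooth periodic functions and let $\eta,\Delta>0$. We denote by $E(p,q;\Psi,\eta,\Delta)$ the set of potentials $V$ with the following property: for every unit vector $e\in\R^j$ there are $\eta$-minimizers $y,y'$ of type $(p,q)$ with
\[
\langle e,\Psi[y]-\Psi[y']\rangle\ge\Delta .
\]
\end{definition}

By coercivity this set is closed under uniform convergence, hence measurable. It is unchanged when constants are added to $V$ or to the $\psi_i$.

\begin{lemma}\label{lem:isolation}
If $|\psi_i|\le1$ and $\|\psi_i\|_H\le B$ for all $i$, then
\[
\PP\big(E(p,q;\Psi,\eta,\Delta)\big)\le C_j\Big(\frac{B\,q\,\eta}{\Delta^2}\Big)^{j},
\]
where $C_j$ depends only on $j$.
\end{lemma}

\begin{proof}
Write $E$ for the event. It is empty if the $\psi_i$ are linearly dependent modulo constants, so assume that they are independent.

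\textbf{Step 1: reduction to Lebesgue measure.} Split \eqref{eq:V} orthogonally with respect to $\|\cdot\|_H$. Up to a constant, we get $V=V^\perp+\langle t,\Psi\rangle$, where $t\in\R^j$ is Gaussian and independent of $V^\perp$. The covariance of $t$ is the inverse of the Gram matrix of the $\psi_i$. By Hadamard's inequality, the density of $t$ is at most $B^j$. It therefore suffices to show, for each fixed $V^\perp$, that the set
\[
Z=\{t\in\R^j\mid V^\perp+\langle t,\Psi\rangle\in E\}
\]
has Lebesgue measure at most $C_j(q\eta/\Delta^2)^j$.

Let $F(t)$ be the least action of a $(p,q)$-configuration for the potential $V^\perp+\langle t,\Psi\rangle$. It is a minimum of affine functions with gradients $\Psi[y]$. So $F$ is concave, and its supergradients have norm at most $q\sqrt j$.

\textbf{Step 2: the gradient image near a point of $Z$.} Let $t\in Z$. If $y$ is an $\eta$-minimizer at $t$ and $\phi=\Psi[y]$, then
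\[
F(t+v)\le F(t)+\eta+\langle\phi,v\rangle\qquad\forall v\in\R^j .
\]
This inequality extends to all $\phi$ in the closed convex hull of these vectors. The hull has width at least $\Delta$ in every direction. By John's theorem it contains a ball of radius $b=\Delta/(2j)$, with some centre $\phi_0$. Consequently
\[
F(t+v)\le F(t)+\eta+\langle\phi_0,v\rangle-b|v| .
\]
Put $\rho=2\eta/b$. If $|\zeta-\phi_0|<b/2$, then $F(t+v)-\langle\zeta,v\rangle<F(t)$ on the sphere $|v|=\rho$. So this function of $v$ has a maximum in the open ball, and $\zeta$ is a supergradient of $F$ there. We have shown that the supergradients of $F$ at the points of the open ball of centre $t$ and radius $\rho$ cover a ball of radius $b/2$.

\textbf{Step 3: counting.} Almost every $\zeta$ is a supergradient of $F$ at no more than one point, since the concave conjugate of $F$ is differentiable almost everywhere in its domain. Consider a $2\rho$-separated subset of $Z$. The balls of radius $\rho$ about its points are disjoint, so the corresponding balls of radius $b/2$ overlap only in null sets. They all lie in a ball of radius $q\sqrt j$. Hence the subset has at most $(2q\sqrt j/b)^j$ points. Taking a maximal one, we cover $Z$ by that many balls of radius $2\rho$. The measure of $Z$ is thus at most a constant times $(q\rho/b)^j$, as required.
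\end{proof}

\section{Proofs of Theorems \ref{thm:holes} and \ref{thm:trees}}\label{sec:holes}

\subsection{Wandering segments produce near-ties}
Fix $V$ and $c$ with $\omega=\alpha'(c)$ irrational.

\begin{definition}
A \emph{wandering segment} is an interval $I=[x,x']$ such that $x<x'$, both endpoints belong to $\A_c$, and $\theta(x)=\theta(x')$. We write $U(I)\subset\T$ for the projection of $\bigcup_{k\in\Z}g^k(\operatorname{int}I)$. Wandering segments are \emph{independent} if their sets $U(I)$ are pairwise disjoint.

The \emph{defect} $d(V,\omega)$ is the supremum of the integers $j\geq0$ for which there are independent wandering segments $I_1,\dots,I_j$ such that $\T\setminus\bigcup_iU(I_i)$ has positive measure.
\end{definition}

Since $\omega$ is irrational, the intervals $g^k(I)$ are pairwise disjoint modulo $1$. Let $\mathcal B$ be the set of the functions $\cos2\pi nx$ and $\sin2\pi nx$, $n\ge1$. For $\Psi\in\mathcal B^j$ and an integer $K\ge1$, put
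\[
E_{p,q}(\Psi,K)=E(p,q;\Psi,K/q^2,1/K).
\]

\begin{lemma}\label{lem:ties}
If $d(V,\omega)\ge j\ge1$, there are $\Psi\in\mathcal B^j$ and $K$ such that $|p_n|\le Kq_n$ and $V\in E_{p_n,q_n}(\Psi,K)$ for all large $n$.
\end{lemma}

\begin{proof}
Let $I_1,\dots,I_j$ be as in the definition of the defect. For a wandering segment $I=[x,x']$ and a smooth periodic function $\psi$, set
\[
\tau_I(\psi)=\sum_{k\in\Z}\big(\psi(g^kx')-\psi(g^kx)\big)=\int_{U(I)}\psi' .
\]
The series converges absolutely.

\textbf{Step 1: the functionals $\tau_{I_i}$ are independent.} Suppose that $\sum_i\lambda_i\tau_{I_i}$ vanishes on $\mathcal B$. Then $\sum_i\lambda_i\mathbf 1_{U(I_i)}$ is constant almost everywhere. It vanishes on a set of positive measure, so every $\lambda_i$ is zero. We can therefore choose $\Psi\in\mathcal B^j$ such that the vectors $\tau_{I_i}(\Psi)$ form a basis of $\R^j$. There is then $\Delta>0$ with
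\begin{equation}\label{eq:basis}
\max_i|\langle e,\tau_{I_i}(\Psi)\rangle|\ge2\Delta\qquad\text{for every unit vector }e .
\end{equation}

\textbf{Step 2: closing up both edges.} Let $I=[x,x']$ be one of the segments, and let $(p,q)=(p_n,q_n)$ with $n$ large. Let $H_k$ be the convex hull of $g^k(I)$ and $g^{k+q}(I)-p$. Then $\theta(H_k)$ is the interval with endpoints $\theta(x)+k\omega$ and $\theta(x)+k\omega+\delta_n$. By (A2), any $q$ consecutive intervals $H_k$ are pairwise disjoint modulo $1$. Hence some $k\in[-3q/4,-q/4]$ satisfies $|H_k|\le3/q$.

Apply Lemma~\ref{lem:closing} with this $k$ to $x$ and to $x'$. We obtain two $9K_0q^{-2}$-minimizers $y,y'$ of type $(p,q)$, and
\[
\Psi[y']-\Psi[y]=\sum_{l=k}^{k+q-1}\big(\Psi(g^lx')-\Psi(g^lx)\big).
\]
Since $k\to-\infty$ and $k+q\to+\infty$ as $n\to\infty$, this vector tends to $\tau_I(\Psi)$.

The type $(p_n,q_n)$ is the same for all $j$ segments. By \eqref{eq:basis}, we get $V\in E(p_n,q_n;\Psi,9K_0q_n^{-2},\Delta)$ for all large $n$. Any integer $K\ge\max(9K_0,1/\Delta,|\omega|+1)$ will do.
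\end{proof}

\subsection{The defect is at most two}
\begin{proposition}\label{prop:defect}
For almost every $V$:
\begin{enumerate}
\item[(i)] $d(V,\omega)\le2$ for every irrational $\omega$;
\item[(ii)] for $j=1,2$, the set $\{\omega\mid d(V,\omega)\ge j\}$ has Hausdorff dimension at most $1-j/2$.
\end{enumerate}
Moreover, for each fixed irrational $\omega$ we have $d(V,\omega)=0$ almost surely.
\end{proposition}

\begin{proof}
There are countably many pairs $(\Psi,K)$, so by Lemma~\ref{lem:ties} we may fix one, with $\Psi\in\mathcal B^j$. Lemma~\ref{lem:isolation} gives
\begin{equation}\label{eq:prob}
\PP\big(E_{p,q}(\Psi,K)\big)\le Cq^{-j},
\end{equation}
with $C$ independent of $p$ and $q$. For each $q$ we consider the $2Kq+1$ values of $p$ with $|p|\le Kq$.

If $j=3$, the sum of these probabilities is finite. By the Borel-Cantelli lemma, almost every $V$ lies in only finitely many of the events. Lemma~\ref{lem:ties} gives (i).

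Let $j\in\{1,2\}$, and let $s>1-j/2$ be rational. By \eqref{eq:prob}, the random sum of $q^{-2s}$ over the pairs $(p,q)$ with $V\in E_{p,q}(\Psi,K)$ has expectation at most $C'\sum_qq^{1-j-2s}<\infty$. So it is almost surely finite. Each $\omega$ associated with $(\Psi,K)$ by Lemma~\ref{lem:ties} satisfies $|\omega-p/q|<q^{-2}$ for infinitely many of these pairs. Such numbers form a set of zero $s$-dimensional Hausdorff measure, which proves (ii).

Finally, for fixed $\omega$ only the convergents matter, and $\sum_n1/q_n<\infty$. Apply \eqref{eq:prob} with $j=1$ and the Borel-Cantelli lemma.
\end{proof}

\subsection{Counting holes and trees}
\begin{proof}[Proof of Theorem~\ref{thm:holes}]
If $\M_c=\R$, then $\theta$ is a homeomorphism and (1) holds. Otherwise $\M_c/\Z$ is a Cantor set. Let $\nu\in\{1,2,\dots,\infty\}$ be the number of its holes plus the number of orbits in $\A_c\setminus\M_c$.

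Choose one gap in each hole. Each orbit in $\A_c\setminus\M_c$ meets the union of the chosen gaps in exactly one point. Cutting finitely many of the chosen gaps at finitely many of these points, we find $l$ independent wandering segments for every finite $l\le\nu$. Any $l-1$ of them leave out the orbit of the last one, which has positive measure. Hence
\[
d(V,\omega)\ge\nu-1 .
\]
Also $d(V,\omega)\ge1$ if $\M_c$ has positive measure, since the orbit of a gap misses $\M_c$. Thus Proposition~\ref{prop:defect}(i) gives $\nu\le3$, and every exceptional $\omega$ has $d(V,\omega)\ge1$. The remaining claims follow from the rest of that proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
In case (1) of Theorem~\ref{thm:holes} we have $\A_c=\R$, so there is no singularity. In case (2), the components of $\R\setminus\A_c$ form exactly $\nu$ orbits, with $1\le\nu\le3$. Apply Proposition~\ref{prop:trees}.
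\end{proof}

\section{Proofs of Theorem \ref{thm:circles} and Corollary \ref{cor:mather}}\label{sec:circles}
In this section $\inf_nn^\sigma a_n>0$, and we put $m=\lceil\sigma/2\rceil+2$, so that $N=m+4$. It suffices to treat each integer $R$ separately. We write $g$ for the circle map of an arbitrary invariant circle of $f_V$ with irrational rotation number $\omega\in[-R,R]$. By Corollary~\ref{cor:denjoy}, we may assume that $\theta$ is a homeomorphism. The constants $C$ may depend on $S$, the weights, $V$ and $R$, but \emph{not on the circle}.

A \emph{cell of level $n$} is an interval with endpoints $z$ and $g^{q_n}(z)-p_n$. Equivalently, it is an interval whose image under $\theta$ has length $|\delta_n|$.

\subsection{Almost periodic orbits are localized}
Put $T_q(x)=\sum_{k=0}^{q-1}g^k(x)$. This function is continuous, $T_q(x+1)=T_q(x)+q$, and $T_q(x')-T_q(x)\ge x'-x$ for $x<x'$.

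\begin{lemma}\label{lem:local}
For almost every $V$ there is $C$ with the following property. Let $q\geq1$ and $p$ be integers and let $0<s\le1$. Suppose that $x<x'$ satisfy
\[
|g^q(x)-x-p|\le s,\qquad|g^q(x')-x'-p|\le s,\qquad T_q(x')-T_q(x)\le\tfrac12 .
\]
Then $T_q(x')-T_q(x)\le Cq^{m+2}s\log(2/s)$.
\end{lemma}

\begin{proof}
The assumptions force $|p|\le(R+2)q$, so we consider only such pairs.

\textbf{Step 1: stability of the Fourier modes.} Let $\chi\in\mathcal B$ have frequency $n$. Then $\|\chi\|_H=O(n^\sigma)$. For $l\ge1$, apply Lemma~\ref{lem:isolation} with
\[
j=1,\qquad\eta=4^{-l},\qquad\Delta=q^2n^{\sigma/2+1}\,l\,2^{-l}.
\]
The probability of the event is $O(q^{-3}n^{-2}l^{-2})$, which is summable over $p,q,\chi,l$. So almost surely only finitely many of these events occur. We always have $|\chi[y]-\chi[y']|\le2q$, so these finitely many cases, and the case $\eta>1/4$, can be absorbed in the constant. We conclude that any two $K_0s^2$-minimizers $y,y'$ of type $(p,q)$ satisfy
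\[
|\chi[y']-\chi[y]|\le Cq^2n^{\sigma/2+1}s\log(2/s).
\]
Now expand a function $\psi\in C^m(\T)$ in Fourier series. As $2m\ge\sigma+4$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:stab}
|\psi[y']-\psi[y]|\le Cq^2s\log(2/s)\,\|\psi\|_{C^m}.
\end{equation}

\textbf{Step 2: a sawtooth test function.} Let $y,y'$ be the configurations obtained from $x,x'$ by Lemma~\ref{lem:closing} with $k=0$. The $q$ intervals $[g^kx,g^kx']$, $0\le k<q$, have total length at most $1/2$. Their projections to $\T$ therefore miss an open arc of length $1/(2q)$. Choose a smooth periodic $\psi$ with $\psi'=1$ outside this arc and $\|\psi\|_{C^m}\le Cq^m$. Then $\psi[y']-\psi[y]=T_q(x')-T_q(x)$, and \eqref{eq:stab} applies.
\end{proof}

\subsection{Cells are not too short}
\begin{lemma}\label{lem:short}
For almost every $V$, every cell $I$ of level $n$ satisfies $|I|\ge C^{-1}q_{n+1}^{-m-3}$.
\end{lemma}

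\begin{proof}
Transport (A3) by $\theta^{-1}$. The cell $I$ splits into two intervals which return into $I$ with types $(p_{n+1},q_{n+1})$ and $(p_n+p_{n+1},q_n+q_{n+1})$, and the two towers over them cover the circle. One of the towers has total length at least $1/2$. Let $(p,q)$ be its type, so that $q\le2q_{n+1}$.

The function $T_q$ increases by at least $1/2$ on the base of this tower. So the base contains points $x<x'$ with $T_q(x')-T_q(x)=1/2$. Both points are moved by at most $|I|$ under $g^q-p$. Lemma~\ref{lem:local} gives
\[
\tfrac12\le Cq_{n+1}^{m+2}\,|I|\log(2/|I|),
\]
and the claim follows.
\end{proof}

\subsection{The rotation number is Diophantine}
\begin{proposition}\label{prop:dioph}
For almost every $V$ we have $q_{n+1}\le Cq_n^N$ for all $n$.
\end{proposition}

\begin{proof}
Write $q=q_n$, $Q=q_{n+1}$ and $G=g^{q}-p_n$. The sequence $z_i=G^i(0)$ is monotone. Since $Q|\delta_n|<1$, the points $z_0,\dots,z_Q$ lie in an interval of length $1$. Cut this interval into $2q$ pieces on each of which $T_q$ increases by $1/2$.

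Fix $s\in(0,1]$ and consider the points $z_i$, $0\le i<Q$, with $s/2<|z_{i+1}-z_i|\le s$. By monotonicity they are $s/2$-separated. By Lemma~\ref{lem:local}, those lying in one piece are contained in an interval of length $Cq^{m+2}s\log(2/s)$. So there are at most $Cq^{m+3}\log(2/s)$ such points in all.

Each step $|z_{i+1}-z_i|$ is the length of a cell of level $n$. By Lemma~\ref{lem:short} it lies between $C^{-1}Q^{-m-3}$ and $1$. Summing over the dyadic values of $s$ in this range, we get
\[
Q\le Cq^{m+3}(\log2Q)^2 .
\]
Hence $Q\le Cq^{m+4}$.
\end{proof}

\subsection{Cells are not too long}
\begin{lemma}\label{lem:long}
Let $\kappa_0=1/(2\lceil\sigma\rceil)$. For almost every $V$, every cell $I$ of level $n$ satisfies $|I|\le Cq_n^{-\kappa_0}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the events.} Fix a smooth function $\varphi:\R\to[0,1]$ supported in $(0,1)$ with $\varphi(1/2)=1$. For $q\ge1$ let $M=\lceil q^{\kappa_0}\rceil$. We may assume that $M\ge7$, since bounded values of $q$ are absorbed in $C$. Let $\varphi_i$ be the periodic extension of $x\mapsto\varphi(Mx-i)$, and let $\Psi_i=(\varphi_i,\dots,\varphi_{i+5})$.

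We have $\|\varphi_i\|_H=O(M^{\lceil\sigma\rceil})=O(q^{1/2})$. For each integer $K$, Lemma~\ref{lem:isolation} with $j=6$ gives
\[
\PP\big(E(p,q;\Psi_i,K/q^2,1/3)\big)=O(q^{-3}).
\]
These probabilities are summable over $q$, $|p|\le(R+2)q$ and $0\le i<M$. So almost surely, for each $K$, none of the events occurs when $q$ is large.

\textbf{Step 2: a long cell produces an event.} Let $(p,q)=(p_n,q_n)$ and $G=g^q-p$. Suppose that a cell $I$ of level $n$ has length at least $7/M$. Then it contains the supports of the six components of some $\Psi_i$, modulo $1$.

By (A2), the intervals $g^k(I)$ with $-q<k\le0$ are pairwise disjoint modulo $1$, and so are the intervals $g^k(G(I))$. Hence for one such $k$ the interval $g^k(I\cup G(I))$ has length at most $2/q$. With this $k$, Lemma~\ref{lem:closing} gives for every $x\in I$ a $4K_0q^{-2}$-minimizer $y$ of type $(p,q)$ with $y_0=x$.

By (A2) again, the other points of a period of $y$ lie outside $I+\Z$. So $\Psi_i[y]=\Psi_i(x)$. As $x$ ranges over $I$, this vector takes the value $0$ and each of the six standard basis vectors. Every unit vector of $\R^6$ has a coordinate of modulus at least $1/3$. Therefore $V\in E(p,q;\Psi_i,K/q^2,1/3)$ for any $K\ge4K_0$.

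By Step 1 this is impossible for large $q$. So $|I|<7/M$ for large $q$, with a threshold independent of the circle.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:circles}]
Given $q$, choose $n$ with $q_n\le q<q_{n+1}$. By (A1), (A2) and Proposition~\ref{prop:dioph},
\[
|q\omega-p|\ge|\delta_n|\ge\frac1{2q_{n+1}}\ge C^{-1}q^{-N}.
\]
This is (i). For (ii), let $J$ be an interval and $t=|\theta(J)|\in(0,1]$.

Let $n$ be the first index with $|\delta_n|\le t$. Then $q_n\le1/t$ by (A1), and $J$ contains a cell of level $n$. Lemma~\ref{lem:short} and Proposition~\ref{prop:dioph} give $|J|\ge C^{-1}t^{N(m+3)}$. So $\theta$ is H\"older.

If $t<|\delta_0|$, let $n$ now be the last index with $|\delta_n|>t$. Then $J$ lies in a cell of level $n$, and
\[
t\ge|\delta_{n+1}|\ge C^{-1}q_{n+1}^{-N}\ge C^{-1}q_n^{-N^2}.
\]
Lemma~\ref{lem:long} gives $|J|\le Ct^{\kappa_0/N^2}$. If $t\ge|\delta_0|$, this bound is trivial because $|\delta_0|\ge C^{-1}$. So $\theta^{-1}$ is H\"older. Since $m+3<N$, the exponent $\kappa=\kappa_0/N^2$ works for both maps.
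\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mather}]
Take $a_n=\varepsilon n^{-r-3}$ and $\sigma=r+3$. Then $N\le r/2+8$. The series \eqref{eq:V} converges almost surely in $C^{r+1}$, and the expectation of $\|V\|_{C^{r+1}}$ is $O(\varepsilon)$. By Theorem~\ref{thm:circles}(i), there is a potential $V$ of norm $O(\varepsilon)$ such that no invariant circle of $f_V$ has an irrational rotation number of exponent greater than $r/2+8$.

By Birkhoff's Lipschitz estimate, the set of potentials admitting an invariant circle with the given rotation number $\omega$ is closed in $C^2$. We may therefore replace $V$ by a partial sum of its Fourier series. Finally $f_V(x,p)=f(x,p+V'(x))$. If $f$ is $C^\infty$, this map is $C^\infty$, and it tends to $f$ in the $C^r$ topology on compact sets as $\varepsilon\to0$.
\end{proof}

\appendix
\section{Continued fractions}\label{app}
Let $\omega$ be irrational. We number its convergents $p_n/q_n$ so that $1=q_0<q_1<\cdots$ and $p_n$ is the integer nearest to $q_n\omega$. We put $\delta_n=q_n\omega-p_n$. The following facts are classical (see for instance \cite[Chapter I]{dMvS93}).
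\begin{itemize}
\item[(A1)] The signs of the $\delta_n$ alternate, $q_{n+2}\ge2q_n$, and $1/(2q_{n+1})<|\delta_n|<1/q_{n+1}$.
\item[(A2)] The distance from $i\omega$ to $\Z$ is greater than $|\delta_n|$ for $0<|i|<q_n$, and at least $|\delta_n|$ for $0<|i|<q_{n+1}$. In particular, any $q_n$ consecutive images of a closed arc of length $|\delta_n|$ under the rotation by $\omega$ are pairwise disjoint.
\item[(A3)] An interval $J$ of length $|\delta_n|$ is the union of two intervals $J'$ and $J''$ with $J'+\delta_{n+1}\subset J$ and $J''+\delta_n+\delta_{n+1}\subset J$. The arcs $J'+k\omega$ for $0\le k<q_{n+1}$ and $J''+k\omega$ for $0\le k<q_n+q_{n+1}$ cover $\T$.
\end{itemize}

\end{document}
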